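\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cO{\mathcal{O}}

\newcommand\FF{\mathbb{F}}
\newcommand\GG{\mathbb{G}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Fbar{\overline{\FF}_p}

\newcommand\rH{\mathrm{H}}
\newcommand\rR{\mathrm{R}}
\newcommand{\frakm}{\mathfrak{m}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\divi}{div}

\title{The classification of splinter surfaces}
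\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify globally $+$-regular pairs $(X,\Delta)$, where $X$ is a projective surface over an algebraically closed field of characteristic $p>0$. Such a pair either is globally $F$-regular, or is crepant to a pair on a rational surface whose anticanonical curve has a period of infinite order and whose $(-2)$-curves satisfy an explicit condition. As applications, we answer a question of Krah and Vial on blow-ups of the plane and we classify graded splinters of dimension $3$. Over $\Fbar$ these are all $F$-regular, and this fails in dimension $4$.
\end{abstract}

\maketitle

\section{Introduction}

In positive characteristic, much of the geometry of Fano varieties and of log terminal singularities is expressed through splitting conditions. One may ask that the structure sheaf split off from high powers of Frobenius, with poles allowed along any given divisor: this is \emph{global $F$-regularity} \cite{SS}. One may also ask that it split off from every finite cover: a variety with this property is called a \emph{splinter}, or \emph{globally $+$-regular} \cite{Bha,BMP}. The first condition implies the second. For rings the converse is a long-standing conjecture (see \cite{Sin,CEMS,DT}), and for projective varieties it has been conjectured that splinters are of Fano type \cite[Conjecture~6.17]{BMP}.

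This paper determines the exact difference between the two conditions for projective surfaces, with an arbitrary boundary. The difference turns out to be non-empty, and it consists of a single class of rational surfaces (Theorem~\ref{thm:main_easy}). By taking cones we obtain the list of all graded splinters of dimension $3$ that are not $F$-regular (Theorem~\ref{thm:graded_easy}). The exceptional surfaces need a transcendental parameter, so the two conjectures hold in these dimensions over the algebraic closure of a finite field; we show that they fail there one dimension higher (Theorem~\ref{thm:finite_easy}).

\subsection{Splinter surfaces}

Let $k$ be an algebraically closed field of characteristic $p>0$. Bhargav Bhatt \cite{Bha} proved that splinters are derived splinters and deduced vanishing theorems for semiample line bundles on them. Johannes Krah and Charles Vial \cite{KV} have made a systematic study of proper splinters. They show that these have negative Kodaira dimension and trivial Nori fundamental group. In \cite[Proposition~11.10]{KV} they show that the blow-up of $\PP^2$ at $9$ points is not a splinter in two situations where its anticanonical divisor is semiample, and they leave open the case of $9$ very general points. A projective splinter whose anticanonical divisor is semiample is known to be globally $F$-regular (see \cite[Theorem~1.4]{LFG}).

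We call $(S,E)$ a \emph{Sakai pair} if $S$ is a smooth projective rational surface, $E\in\vert -K_S\vert$ is an ordinary elliptic curve or a cycle of rational curves, and the line bundle $\cO_E(E)$ is numerically trivial of infinite order. Over the complex numbers, surfaces of this kind underlie the elliptic and multiplicative discrete Painlev\'e equations \cite{Sak}. The curves on $S$ that are disjoint from $E$ form an ADE configuration. We say that the pair is \emph{admissible} if this configuration contracts to $F$-regular singularities and is not of type $8A_1$.

\begin{theorem}\label{thm:main_easy}
Let $X$ be a normal projective surface over $k$ and let $\Delta$ be an effective $\QQ$-divisor on $X$. Then $(X,\Delta)$ is globally $+$-regular if and only if either it is globally $F$-regular, or it arises from an admissible Sakai pair by blowing up nodes of the anticanonical curve, putting coefficients in $[0,1)$ on that curve, and performing a crepant contraction. The two cases exclude each other. (The full statement is Theorem~\ref{thm:main}.)
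\end{theorem}

In the second case $-(K_X+\Delta)$ is not big. In particular Theorem~\ref{thm:main_easy} answers the question of Krah and Vial.

\begin{corollary}\label{cor:points}
If $k$ is uncountable, then the blow-up of $\PP^2_k$ at $r$ very general points is a splinter if and only if $r\leq 9$. For $r=9$ it is neither globally $F$-regular nor of Fano type.
\end{corollary}

The reason why admissible pairs give splinters is topological. The curve $E$ has a connected \'etale $\ZZ/p$-cover, and if $S$ is not a splinter then this cover becomes trivial on the preimage of $E$ in some finite Galois cover of $S$. We prove that such a preimage is always connected. Hence the cover of $E$ would extend to $S$ away from finitely many rational curves, which is impossible. For the connectedness we use the Albanese argument by which three disjoint divisors with proportional classes define a fibration; it is due to Totaro \cite{Tot}, Pereira \cite{Per} and Bogomolov--Pirutka--Silberstein \cite{BPS}. For the converse we study the Zariski decomposition of $-(K_X+\Delta)$, as Gongyo and Takagi \cite{GT} do for $F$-split surfaces.

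\subsection{Graded splinters}

A splinter ring of characteristic $p$ is known to be $F$-regular if it is Gorenstein (Hochster--Huneke \cite{HH}), if it is $\QQ$-Gorenstein (Singh \cite{Sin}), and more generally if its anticanonical algebra is finitely generated (Chiecchio--Enescu--Miller--Schwede \cite{CEMS}). These results cover dimension $2$.

By a theorem of Demazure \cite{Dem}, a normal graded domain $R$ is the section ring of an ample $\QQ$-divisor on $X=\Proj R$. The denominators of this divisor define a boundary $\Delta$ on $X$. Watanabe \cite{Wat91} showed that the $F$-regularity of $R$ can be read off from $(X,\Delta)$. We prove the same for the splinter property, in every dimension. The difficulty is that a finite extension of $R$ need not be graded.

\begin{theorem}\label{thm:graded_easy}
A normal graded domain over $k$ is a splinter if and only if the associated pair $(X,\Delta)$ is globally $+$-regular. Consequently, the graded splinters of dimension $3$ that are not strongly $F$-regular are exactly those whose pair arises from an admissible Sakai pair. (The full statement is Theorem~\ref{thm:graded}.)
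\end{theorem}

\subsection{Finite fields}

There are no Sakai pairs over $\Fbar$, because there every numerically trivial line bundle has finite order. On the other hand, the period of a Sakai pair can be used as a coordinate on a threefold.

\begin{theorem}\label{thm:finite_easy}
Over $\Fbar$, every globally $+$-regular projective surface pair is globally $F$-regular and every graded splinter of dimension $3$ is strongly $F$-regular. For every $p$, both assertions are false one dimension higher. (The full statement is Theorem~\ref{thm:finite}.)
\end{theorem}

A similar dependence on the ground field is known for ideals in graded rings of dimension $2$: tight closure equals plus closure over finite fields by work of Brenner \cite{Bre}, but not in general by work of Brenner and Monsky \cite{BM}.

\subsection{Outline of the article}

Section~\ref{sec:prelim} collects the results that we quote and proves some lemmata on birational morphisms and on $\GG_m$-torsors. Section~\ref{sec:sakai} decides which Sakai pairs give splinters. Theorem~\ref{thm:main_easy} and Corollary~\ref{cor:points} are proved in \S\ref{sec:classification}, Theorem~\ref{thm:graded_easy} in \S\ref{sec:graded}, and Theorem~\ref{thm:finite_easy} in \S\ref{sec:finite}.

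\subsection{Notation and conventions}

The field $k$ is algebraically closed of characteristic $p>0$. Varieties are integral. The absolute Frobenius is denoted by $F$, and $q$ always stands for $p^e$.

A \emph{finite cover} of a normal variety $X$ is a finite surjective morphism $f\colon Z\to X$ from a normal variety. Since $k$ is perfect, we may regard $F^e$ as a finite cover. Weil $\QQ$-divisors are pulled back along finite covers by restricting to the smooth locus of $X$. If $B\subseteq X$ is closed, then $B_Z$ is $f^{-1}(B)$ with its reduced structure and $\cI_{B_Z}$ is its ideal sheaf.

A \emph{pair} $(X,\Delta)$ consists of a normal projective variety and an effective $\QQ$-divisor. A \emph{cycle of rational curves} may be an irreducible nodal curve. The Iitaka dimension of a divisor $D$ is denoted by $\kappa(D)$; it is invariant under pull-back by surjective morphisms of normal projective varieties. A \emph{graded ring} is a finitely generated $\NN$-graded $k$-algebra whose degree zero part is $k$.

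\section{Preliminaries on splinters}\label{sec:prelim}

\subsection{Definitions and known results}

\begin{definition}
A pair $(X,\Delta)$ is \emph{globally $+$-regular} if $\cO_X\to f_*\cO_Z(\lfloor f^*\Delta\rfloor)$ splits for every finite cover $f\colon Z\to X$. It is \emph{globally $F$-regular} if for every effective divisor $D$ there is $e>0$ such that $\cO_X\to F^e_*\cO_X(\lceil (q-1)\Delta\rceil+D)$ splits. We say that $X$ is a \emph{splinter} if $(X,0)$ is globally $+$-regular. A noetherian domain is a \emph{splinter} if it is a direct summand of each of its module-finite extension domains.
\end{definition}

Both properties of pairs are preserved when $\Delta$ is decreased. The local rings of a splinter are splinters. We will use the following results.

\begin{theorem}\label{thm:known} \
\begin{enumerate}
\item[(i)] {\rm(\cite[Theorem~1.5]{Bha})} Let $h\colon Z\to T$ be a proper morphism of varieties over $k$, with $Z$ normal. There is a finite cover $Z'\to Z$ such that, if $h'\colon Z'\to T$ is the composite, the map $\rR h_*\cO_Z\to\rR h'_*\cO_{Z'}$ factors through the sheaf $h'_*\cO_{Z'}$. In particular $\rH^i(X,\cO_X)=0$ for $i>0$ if $X$ is a projective splinter.
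\item[(ii)] {\rm(\cite[Theorem~5.1]{Smi94})} Let $(A,\frakm)$ be an excellent local domain of characteristic $p$ and dimension $d$, and let $\eta\in\rH^d_\frakm(A)$. If there is $c\neq0$ in $A$ such that $cF^e(\eta)=0$ for all $e\gg0$, then $\eta$ maps to zero in $\rH^d_\frakm(A')$ for some module-finite extension domain $A'$.
\item[(iii)] {\rm(\cite{Smi94,Smi97,Lip})} A surface whose local rings are splinters has rational singularities, and rational surface singularities are $\QQ$-factorial.
\item[(iv)] {\rm(\cite{HH,Har})} A rational double point is a splinter if and only if it is $F$-regular. This happens exactly for the types $A_n$; $D_n$ with $p\geq3$; $E_6$ and $E_7$ with $p\geq5$; $E_8$ with $p\geq7$.
\item[(v)] {\rm(\cite[Theorem~4.3]{SS}, \cite[\S6]{BMP})} If $(X,\Delta)$ is globally $F$-regular, then $-(K_X+\Delta)$ is big and $(X,\Delta)$ is globally $+$-regular.
\end{enumerate}
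\end{theorem}

Let $(X,\Delta)$ be a pair of dimension $d$ and fix a canonical divisor $K_X$. We say that a finite cover $f\colon Z\to X$ is \emph{adapted} if $f^*\Delta$ is an integral divisor. In this case we denote by
\[
\eta_f\in\rH^d\bigl(Z,\cO_Z(f^*(K_X+\Delta))\bigr)
\]
the image of a fixed generator of $\rH^d(X,\cO_X(K_X))\simeq k$. These classes are compatible with pull-back to further covers.

\begin{lemma}\label{lemma:criterion}
Let $f\colon Z\to X$ be a finite cover and let $G$ be an effective Weil divisor on $Z$. Then $\cO_X\to f_*\cO_Z(G)$ splits if and only if
\[
\rH^d(X,\cO_X(K_X))\to\rH^d(Z,\cO_Z(f^*K_X+G))
\]
is non-zero. In particular, $(X,\Delta)$ is globally $+$-regular if and only if $\eta_f\neq0$ for every adapted cover $f$.
\end{lemma}

\begin{proof}
The map splits if and only if evaluation at $1$, from $\Hom(f_*\cO_Z(G),\cO_X)$ to $\rH^0(X,\cO_X)=k$, is non-zero. Homomorphisms between reflexive sheaves may be computed on the smooth locus, so this group equals $\Hom(f_*\cO_Z(f^*K_X+G),\cO_X(K_X))$. The first assertion now follows from Serre duality. The second follows because every finite cover is dominated by an adapted one.
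\end{proof}

\subsection{Birational morphisms}

The next lemma is known (see \cite[\S6]{BMP} and \cite[Lemma~2.2]{CTW}).

\begin{lemma}\label{lemma:birational}
Let $(Y,\Delta_Y)$ be a pair, let $\mu\colon Y\to X$ be a birational morphism to a normal projective variety, and set $\Delta=\mu_*\Delta_Y$. If $(Y,\Delta_Y)$ is globally $+$-regular, then so is $(X,\Delta)$. The converse holds if $K_X+\Delta$ is $\QQ$-Cartier and $K_Y+\Delta_Y=\mu^*(K_X+\Delta)$. The same statements hold for global $F$-regularity.
\end{lemma}

\begin{proof}
We recall the argument for global $+$-regularity. For the first assertion, restrict a splitting to the open subset of $X$ over which $\mu$ is an isomorphism and extend it by reflexivity.

For the converse, let $g\colon W\to Y$ be an adapted cover with $\eta_g=0$. Let $f\colon Z\to X$ be the normalisation of $X$ in $k(W)$ and let $h\colon W\to Z$ be the induced morphism. After enlarging $W$ we may assume that $M=f^*(K_X+\Delta)$ is Cartier. The class $\eta_f$ dies in $\rH^d(Z,\cO_Z(M)\otimes\rR h_*\cO_W)$. By Theorem~\ref{thm:known}(i) it dies in $\rH^d(Z,\cO_Z(M)\otimes h'_*\cO_{W'})$ for some finite cover $W'\to W$. So it dies on the Stein factorisation of $W'\to Z$, which is a finite cover of $X$.
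\end{proof}

\begin{lemma}\label{lemma:contraction}
Let $Y$ be a smooth projective surface which is a splinter, and let $C\subset Y$ be a union of curves with negative definite intersection matrix. Then $C$ can be contracted to a normal $\QQ$-factorial projective surface.
\end{lemma}

\begin{proof}
By \cite[Corollary~6.12]{Art70} there is a contraction $c\colon Y\to T$ of $C$ to a normal algebraic space. By \cite[Tag~09YC]{Stacks} there is a finite surjective morphism $W\to T$ from a scheme, which we may take to be integral. Let $f\colon Z\to Y$ be the normalisation of the dominant component of $Y\times_TW$. Applying Theorem~\ref{thm:known}(i) to $Z\to W$, we find a finite cover $f'\colon Z'\to Y$ such that $\rR^1c_*\cO_Y\to\rR^1c_*f'_*\cO_{Z'}$ is zero. This map is also split injective, so $\rR^1c_*\cO_Y=0$. Therefore $\rH^1(D,\cO_D)=0$ for every effective divisor $D$ supported on $C$. By \cite[Theorem~2.3]{Art62}, $T$ is a projective surface with rational singularities, and it is $\QQ$-factorial by Theorem~\ref{thm:known}(iii).
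\end{proof}

\subsection{Frobenius modules and torsors}

The following lemma produces a finite cover out of a coherent sheaf with a Frobenius action.

\begin{lemma}\label{lemma:frobenius_module}
Let $T$ be a normal variety, let $\cG$ be a coherent sheaf on $T$, and let $\varphi\colon\cG\to\cG$ be an additive map such that $\varphi(ax)=a^p\varphi(x)$ for $a\in\cO_T$. Let $u\in\rH^0(T,\cG)$ be non-zero at the generic point and satisfy $\varphi(u)=u$. Then there are a finite cover $g\colon T'\to T$ and an $\cO_T$-linear map $\lambda\colon\cG\to g_*\cO_{T'}$ with $\lambda(u)=1$.
\end{lemma}

\begin{proof}
Let $\overline K$ be an algebraic closure of $k(T)$. The map $\varphi$ induces a $p$-linear endomorphism of the finite dimensional vector space $\cG\otimes\overline K$. This space is the direct sum of a subspace on which $\varphi$ is nilpotent and of a subspace with a basis of $\varphi$-fixed vectors \cite[\S14]{Mum}. We may take $u$ as a member of this basis. The corresponding coordinate $\lambda\colon\cG\to\overline K$ satisfies $\lambda(u)=1$ and $\lambda(\varphi(x))=\lambda(x)^p$.

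The image of $\lambda$ lies in a finite extension of $k(T)$; let $T'$ be the normalisation of $T$ in it. Let $U\subseteq T$ be an affine open subset and let $x\in\cG(U)$. All the powers $\lambda(x)^q$ lie in the finitely generated $\cO(U)$-module $\lambda(\cG(U))$. Hence $\lambda(x)$ has no poles on $g^{-1}(U)$.
\end{proof}

\begin{lemma}\label{lemma:torsor}
Let $T$ be a normal variety, let $V\to T$ be a $\GG_m$-torsor, let $W\to V$ be a finite cover, and let $h\colon W\to T$ be the composite. Then there are a finite cover $g\colon T'\to T$ and an $\cO_T$-linear map $h_*\cO_W\to g_*\cO_{T'}$ sending $1$ to $1$.

In particular, if $M$ is a Weil divisor on $T$ and a class in $\rH^i(T,\cO_T(M))$ dies in $\rH^i(W,h^*\cO_T(M))$, then it dies in $\rH^i(T',\cO_{T'}(g^*M))$.
\end{lemma}

\begin{proof}
Compactify $V$ to a $\PP^1$-bundle over $T$ by adding two sections. Let $\overline h\colon\overline W\to T$ be its normalisation in $k(W)$, and let $W_0,W_\infty\subset\overline W$ be the preimages of the two sections. Let $\cI$ be the ideal of the reduced subscheme $W_0\cup W_\infty$. The sheaf $\cG=\rR^1\overline h_*\cI$ is coherent, and the $p$th power map of $\cI$ acts on it. The open subsets $\overline W\setminus W_\infty$ and $\overline W\setminus W_0$ are affine over $T$ and intersect in $W$. So \v Cech cohomology presents $\cG$ as a quotient of $h_*\cO_W$. The image $u$ of $1$ is fixed by Frobenius.

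We check that $u$ is generically non-zero. Otherwise, on the generic fibre of $\overline h$, which is a complete integral curve, we would have $1=a+b$, where $a$ is regular outside $W_\infty$ and vanishes on $W_0$, and $b$ is regular outside $W_0$ and vanishes on $W_\infty$. Then $a=1-b$ would be regular everywhere, equal to $0$ on $W_0$ and equal to $1$ on $W_\infty$. This is absurd. Now we apply Lemma~\ref{lemma:frobenius_module}. The last assertion follows by tensoring with $\cO_T(M)$, because $h$ is affine.
\end{proof}

\section{Sakai pairs}\label{sec:sakai}

\begin{definition}
A \emph{Sakai pair} $(S,E)$ consists of a smooth projective rational surface $S$ and a reduced curve $E\in\vert-K_S\vert$ such that
\begin{enumerate}
\item[(i)] $E$ is an ordinary elliptic curve or a cycle of rational curves;
\item[(ii)] $\cO_E(E)$ has degree zero on each component of $E$ and has infinite order in $\Pic(E)$.
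\end{enumerate}
A \emph{corner blow-up} of $(S,E)$ is a pair $(Y,B)$ obtained from $(S,E)$ by repeating, zero or more times, the following operation: blow up a node of the curve and replace the curve with its reduced total transform. Note that $B\in\vert-K_Y\vert$.
\end{definition}

Let $(S,E)$ be a Sakai pair. The divisor $E$ is nef and $E^2=0$. By (ii) we have $\rH^0(E,\cO_E(mE))=0$ for all $m>0$, so $\kappa(E)=0$.

Let $D$ be a non-zero effective divisor disjoint from $E$. By the Hodge index theorem $D^2\leq0$. If $D^2=0$, then $D$ would be proportional to $E$ in $\Pic(S)$, against $\kappa(E)=0$. So $D^2<0$. It follows that the irreducible curves disjoint from $E$ are $(-2)$-curves and have negative definite intersection matrix. They form a finite ADE configuration, whose type we denote by $\Phi(S,E)$. Let $S\to\overline S$ be their contraction \cite{Art62}. The projective surface $\overline S$ has rational double points, it is smooth along $E$, and $\overline S\setminus E$ contains no complete curves.

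\begin{definition}
A Sakai pair $(S,E)$ is \emph{admissible} if $\Phi(S,E)\neq8A_1$ and each connected component of $\Phi(S,E)$ is in the list of Theorem~\ref{thm:known}(iv).
\end{definition}

\begin{theorem}\label{thm:sakai}
Let $(S,E)$ be a Sakai pair.

\smallskip

{\rm (A)} If $S$ is a splinter, then $(S,E)$ is admissible.

\smallskip

{\rm (B)} Assume that $(S,E)$ is admissible. Let $(Y,B)$ be a corner blow-up of $(S,E)$ and let $\Delta_Y$ be a $\QQ$-divisor supported on $B$ with coefficients in $[0,1)$. Then $(Y,\Delta_Y)$ is globally $+$-regular.
\end{theorem}

\begin{example}
Assume that $k\neq\Fbar$, so that every elliptic curve over $k$ has points of infinite order. Take a weak del Pezzo surface of degree $1$ with a configuration of $(-2)$-curves of type $E_8$ and with a smooth ordinary anticanonical curve. Blow up a point of this curve whose difference from the anticanonical base point has infinite order. We get a Sakai pair with $\Phi=E_8$. Its surface is a splinter if and only if $p\geq7$.

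Now let $p$ be odd and let $L$ be a line bundle of degree zero and infinite order on an ordinary elliptic curve. The complement of the two disjoint sections in $\PP(\cO\oplus L)$ is a semiabelian surface. Its inversion extends to an involution that exchanges the two sections and has $8$ fixed points. The minimal resolution of the quotient is a Sakai pair with $\Phi=8A_1$. Its surface is never a splinter.
\end{example}

We prove (A) first. The proof of (B) needs three lemmata.

\begin{proof}[Proof of Theorem~\ref{thm:sakai}(A)]
By Lemma~\ref{lemma:birational}, $\overline S$ is a splinter, so its singularities are in the list of Theorem~\ref{thm:known}(iv). Assume for a contradiction that $\Phi(S,E)=8A_1$, and let $C_1,\dots,C_8$ be the $(-2)$-curves.

The lattice $\Pic(S)$ is unimodular of rank $10$. The classes of the $C_i$ span a totally isotropic subspace of $\Pic(S)\otimes\FF_2$, which has dimension at most $5$. So they satisfy at least $3$ independent relations modulo $2$. Each non-trivial relation $\sum_{i\in I}C_i\sim2D_I$ gives an element $D_I$ of order $2$ in $\Cl(\overline S)=\Pic(S)/\langle C_1,\dots,C_8\rangle$, and distinct subsets $I$ give distinct elements. Hence the $2$-torsion subgroup of $\Cl(\overline S)$ has order at least $8$. The $2$-torsion subgroup of $\Pic(E)$ has order at most $4$. So there is a Weil divisor $D$ of order $2$ on $\overline S$ whose restriction to $E$ is trivial.

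In the exact sequence
\[
\rH^1(\overline S,\cO(D))\to\rH^1(E,\cO_E)\to\rH^2(\overline S,\cO(D-E))
\]
the middle term is non-zero and the last term is dual to $\rH^0(\overline S,\cO(-D))=0$. Therefore $\rH^1(\overline S,\cO(D))\neq0$. The divisor $D$ becomes principal on a finite cover. So by Theorem~\ref{thm:known}(i) there is a finite cover $f\colon Z\to\overline S$ such that $\cO(D)\to f_*\cO_Z(f^*D)$ is zero on $\rH^1$. But this map splits, as one sees by twisting a splitting of $\cO\to f_*\cO_Z$ on the smooth locus. This is a contradiction.
\end{proof}

From now until the end of this section $(S,E)$ is admissible and $(Y,B)$ is a corner blow-up of it. We denote by $Y\to\overline Y$ the contraction of the curves disjoint from $B$, so that $\overline Y\setminus B=\overline S\setminus E$.

\begin{lemma}\label{lemma:cyclic}
Let $T\to\overline Y$ be a finite cover which is Galois with group $\ZZ/\ell$, where $\ell$ is a prime. Assume that $\ZZ/\ell$ acts freely on the points of $B_T$. Then $T\to\overline Y$ is \'etale outside finitely many points and $\ell\neq p$.
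\end{lemma}

\begin{proof}
The image of the fixed locus is closed in $\overline Y$ and disjoint from $B$, so it is finite. This proves the first assertion.

Assume that $\ell=p$. Let $t\in T$ be a fixed point and let $y$ be its image. The extension $\cO_{\overline Y,y}\subset\cO_{T,t}$ of normal domains is finite and \'etale in codimension $1$. Hence $\Hom(\cO_{T,t},\cO_{\overline Y,y})$ is generated by the trace as an $\cO_{T,t}$-module. The trace of $a\in\cO_{T,t}$ is the sum of $p$ conjugates of $a$, which all have the same value at $t$; so it vanishes at $y$. Therefore the extension does not split, against admissibility.

So there are no fixed points. Then $T\times_{\overline Y}Y$ is a connected \'etale $\ZZ/p$-cover of $Y$. This is impossible because $\rH^1(Y,\cO_Y)=0$.
\end{proof}

\begin{lemma}\label{lemma:connected}
For every finite cover $Z\to\overline Y$, the curve $B_Z$ is connected.
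\end{lemma}

\begin{proof}
The morphism from $Z$ to the normalisation of $\overline S$ in $k(Z)$ has connected fibres, so we may assume that $(Y,B)=(S,E)$. We may enlarge $Z$, and purely inseparable covers are homeomorphisms. So we may assume that $Z\to\overline S$ is Galois with group $G$. This group permutes transitively the connected components of $E_Z$. Let $r$ be their number.

\medskip

We first exclude $r\geq3$. Let $\tilde Z\to Z$ be a resolution. The pull-back of $E$ to $\tilde Z$ is a sum $E_1+\dots+E_r$ of pairwise disjoint connected effective divisors. Each $E_i$ has degree zero on all of its components, so it is nef with $E_i^2=0$. Moreover $\kappa(E_i)\leq\kappa(E)=0$. By the Hodge index theorem the $E_i$ are numerically proportional. So there are positive integers $a_1,a_2$ such that $\xi=\cO(a_1E_1-a_2E_2)$ is a point of the abelian variety $A=\Pic^0(\tilde Z)_{\mathrm{red}}$. The point $\xi$ has infinite order, because $\kappa(E_1)=0$.

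Consider the restriction homomorphism from $A$ to the product of the Jacobians of the normalised components of $E_3$. Its kernel contains $\xi$, so it contains a non-zero abelian subvariety $A'$. The composite of the Albanese morphism $\tilde Z\to A^\vee$ with the surjection $A^\vee\to A'^\vee$ is not constant, and it contracts the connected curve $E_3$ to a point. Let $H$ be the pull-back to $\tilde Z$ of an ample divisor on $A'^\vee$. Then $H$ is nef and $H\cdot E_3=0$, so $H^2=0$ by the Hodge index theorem. Hence the image of $\tilde Z$ is a curve and $E_3$ is contained in a fibre of the Stein factorisation. By Zariski's lemma $E_3$ is a rational multiple of that fibre. This contradicts $\kappa(E_3)=0$.

\medskip

We now exclude $r=2$. Let $T$ be the quotient of $Z$ by the stabiliser of a connected component of $E_Z$. Then $T\to\overline S$ is a Galois double cover whose involution exchanges the two connected components $E',E''$ of $E_T$. By Lemma~\ref{lemma:cyclic}, $p$ is odd and $T\to\overline S$ is \'etale in codimension $1$. So $T$ has at worst rational double points and $K_T\sim-E'-E''$.

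Let $\tilde T$ be the minimal resolution of $T$. Then $K_{\tilde T}\sim-E'-E''$ and $K_{\tilde T}^2=0$. Since $E'+E''$ is disconnected, Serre duality gives
\[
h^1(\tilde T,\cO)=h^1(\tilde T,\cO(-E'-E''))\geq1.
\]
So $\tilde T$ is obtained by $m$ blow-ups from a $\PP^1$-bundle over a curve of genus $g\geq1$, and $0=K_{\tilde T}^2=8(1-g)-m$. Thus $g=1$ and $m=0$. In particular $\tilde T$ contains no $(-2)$-curves, so $T$ is smooth and $\chi(\cO_T)=0$.

It follows that the singular points of $\overline S$ are the images of the isolated fixed points of the involution, so $\Phi(S,E)=nA_1$ for some $n$. The blow-up of $T$ at the fixed points is a double cover of $S$ branched along the $n$ disjoint $(-2)$-curves. If $2D$ is the class of the branch divisor, then
\[
0=\chi(\cO_T)=2\chi(\cO_S)+\tfrac12D\cdot(D+K_S)=2-\tfrac n4 .
\]
So $n=8$, against admissibility.
\end{proof}

\begin{lemma}\label{lemma:survives}
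For every finite cover $Z\to Y$, the pull-back map
\[
\rH^2(Y,\cO_Y(-B))\to\rH^2(Z,\cI_{B_Z})
\]
is injective.
\end{lemma}

\begin{proof}
Since $Y$ is rational, the connecting map $\rH^1(B,\cO_B)\to\rH^2(Y,\cO_Y(-B))$ is an isomorphism of $1$-dimensional spaces. Frobenius acts bijectively on them, because $B$ is an ordinary elliptic curve or a cycle. Recall that for a proper $k$-scheme the fixed vectors of Frobenius in $\rH^1(\cO)$ classify \'etale $\ZZ/p$-torsors. So $\rH^1(B,\cO_B)$ is spanned by the class $\tau$ of a connected $\ZZ/p$-torsor $B'\to B$.

Assume that the map in the statement is zero. Consider the exact sequence
\[
\rH^1(Z,\cO_Z)\to\rH^1(B_Z,\cO_{B_Z})\to\rH^2(Z,\cI_{B_Z}),
\]
which is compatible with Frobenius. Taking fixed vectors is an exact functor on finite dimensional $k$-vector spaces with a $p$-linear endomorphism. Hence the pull-back of $\tau$ to $B_Z$ is the restriction of a $\ZZ/p$-torsor over $Z$. After replacing $Z$ with a connected component of this torsor, we may assume that $\tau$ is trivial on $B_Z$.

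This last property depends only on the field $k(Z)$, it is preserved when $Z$ is enlarged, and it is insensitive to purely inseparable covers. So there is a Galois cover $Z\to\overline Y$, with group $G$, together with a morphism $\sigma\colon B_Z\to B'$ over $B$.

By Lemma~\ref{lemma:connected} the curve $B_Z$ is connected. So for each $g\in G$ there is a unique $\chi(g)\in\ZZ/p$ such that $\sigma\circ g=\chi(g)\cdot\sigma$. The map $\chi\colon G\to\ZZ/p$ is a homomorphism. If it were trivial, the closed subset $\sigma(B_Z)$ would contain exactly one point of each fibre of $B'\to B$, and its $p$ translates would disconnect $B'$. So $\chi$ is surjective. Moreover $\chi$ vanishes on the stabiliser of every closed point of $B_Z$, because $\ZZ/p$ acts freely on $B'$. Therefore $Z/\ker\chi\to\overline Y$ is a Galois cover whose group $\ZZ/p$ acts freely over $B$. This contradicts Lemma~\ref{lemma:cyclic}.
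\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sakai}(B)]
Take $K_Y=-B$ and let $f\colon Z\to Y$ be a cover adapted to $\Delta_Y$. The divisor $f^*(B-\Delta_Y)$ is integral and effective, and its support is the whole of $B_Z$. Hence
\[
\cO_Z(f^*(K_Y+\Delta_Y))\subseteq\cI_{B_Z}.
\]
By Lemma~\ref{lemma:survives} the image of $\eta_f$ in $\rH^2(Z,\cI_{B_Z})$ is non-zero. We conclude by Lemma~\ref{lemma:criterion}.
\end{proof}

\section{Globally \texorpdfstring{$+$}{+}-regular surface pairs}\label{sec:classification}

Here we show that Theorem~\ref{thm:sakai} accounts for all the globally $+$-regular surface pairs that are not globally $F$-regular.

\begin{theorem}\label{thm:main}
Let $(X,\Delta)$ be a pair of dimension $2$ over $k$. Then $(X,\Delta)$ is globally $+$-regular if and only if one of the following mutually exclusive conditions holds.
\begin{enumerate}
\item[(a)] $(X,\Delta)$ is globally $F$-regular.
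\item[(b)] $K_X+\Delta$ is $\QQ$-Cartier, and there are a corner blow-up $(Y,B)$ of an admissible Sakai pair and a birational morphism $\mu\colon Y\to X$ such that the $\QQ$-divisor $\Delta_Y$ defined by
\[
K_Y+\Delta_Y=\mu^*(K_X+\Delta)
\]
is supported on $B$ and has coefficients in $[0,1)$.
\end{enumerate}
In case {\rm(b)} one may take $\mu$ to be the minimal resolution of $X$.
\end{theorem}

The proof reduces to the case in which $-(K_X+\Delta)$ is nef. The next three lemmata treat the three possibilities for this divisor. The first one is a version for pairs of the known result on semiample anticanonical divisors mentioned in the introduction.

\begin{lemma}\label{lemma:ample}
Let $(X,\Delta)$ be a globally $+$-regular pair of dimension $2$ such that $-(K_X+\Delta)$ is $\QQ$-Cartier and ample. Then $(X,\Delta)$ is globally $F$-regular.
\end{lemma}

\begin{proof}
Choose an adapted cover $f\colon Z\to X$ such that $M=-f^*(K_X+\Delta)$ is Cartier. Let $A=\bigoplus_{n\geq0}\rH^0(Z,\cO_Z(nM))$, with irrelevant ideal $\frakm$. Then $V=\Spec A\setminus\{\frakm\}$ is a $\GG_m$-torsor over $Z$, and $\eta_f$ is an element of degree $-1$ in
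\[
\rH^3_\frakm(A)=\rH^2(V,\cO_V)=\bigoplus_{n\in\ZZ}\rH^2(Z,\cO_Z(nM)).
\]
Under the canonical trivialisation of the pull-back of $\cO_Z(-M)$ to $V$, this element is the pull-back of $\eta_f$. By Lemma~\ref{lemma:criterion} and Lemma~\ref{lemma:torsor} it does not die in any finite extension of $A$. By Theorem~\ref{thm:known}(ii), for every non-zero $c\in A$ there is $e>0$ such that $cF^e(\eta_f)\neq0$.

Let $D$ be an effective divisor on $X$. Choose a non-zero homogeneous $c\in A$ whose divisor on $Z$ satisfies $\divi(c)\geq f^*(D+\lceil\Delta\rceil)$, and choose $e$ as above. Then the composite
\[
\rH^2(X,\cO(K_X))\to\rH^2(X,\cO(qK_X+\lceil q\Delta\rceil+D))\to\rH^2(Z,\cO(-qM+\divi(c)))
\]
is non-zero. By Lemma~\ref{lemma:criterion} the map $\cO_X\to F^e_*\cO_X(\lceil q\Delta\rceil+D)$ splits.
\end{proof}

\begin{lemma}\label{lemma:semiample}
Let $(Y,\Theta)$ be a globally $+$-regular pair, where $Y$ is a smooth surface. If $P=-(K_Y+\Theta)$ is semiample, then $P$ is big.
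\end{lemma}

\begin{proof}
Otherwise $mP$ is linearly equivalent to the pull-back of a divisor on $C$, for some $m>0$ and some surjective morphism $Y\to C$ to a smooth curve or a point. The class of this divisor becomes divisible by $m$ on a finite cover $C'$ of $C$. After base change and extraction of the $m$th root of a rational function, we get an adapted cover $f\colon Z\to Y$, a morphism $h\colon Z\to C'$ and a divisor $A$ on $C'$ such that $f^*P\sim h^*A$. Then
\[
\eta_f\in\rH^2(C',\cO(-A)\otimes\rR h_*\cO_Z).
\]
A coherent sheaf on $C'$ has no $\rH^2$. So by Theorem~\ref{thm:known}(i) the class $\eta_f$ dies on a finite cover, against Lemma~\ref{lemma:criterion}.
\end{proof}

\begin{lemma}\label{lemma:not_semiample}
Let $(Y,\Theta)$ be a globally $+$-regular pair, where $Y$ is a smooth surface. Assume that $P=-(K_Y+\Theta)$ is nef and not big. Then there is a curve $B$ such that $(Y,B)$ is a corner blow-up of an admissible Sakai pair and $\Theta$ is supported on $B$ with coefficients in $[0,1)$.
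\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:semiample}, $P$ is not semiample. By Theorem~\ref{thm:known}(i) we have $\rH^1(Y,\cO_Y)=0$, so numerical equivalence and $\QQ$-linear equivalence coincide on $Y$. In particular $P\not\equiv0$. Hence $K_Y=-P-\Theta$ has negative degree on ample divisors, and $Y$ is rational by Castelnuovo's criterion.

\medskip

We claim that $\kappa(P)=0$ and $K_Y\cdot P=0$. Suppose that a multiple of $P$ has a non-zero moving part $M$. From $P^2=0$ we get $P\cdot M=0$. By the Hodge index theorem $M^2=0$ and $M$ is proportional to $P$. So $\vert M\vert$ is base point free and $P$ is semiample, which is false. Thus $\kappa(P)\leq0$. On the other hand $K_Y\cdot P=-\Theta\cdot P\leq0$, and Riemann--Roch gives
\[
h^0(Y,\cO(nP))\geq1-\tfrac n2K_Y\cdot P
\]
for all $n>0$ such that $nP$ is integral. This proves the claim.

\medskip

Now we construct the Sakai pair. Contract successively $(-1)$-curves on which $P$ has degree zero, until none is left. We obtain $\rho\colon Y\to S$ with $S$ smooth and $P=\rho^*P_S$. Let $E$ be the effective integral divisor with coprime coefficients such that $P_S\sim_\QQ cE$ for some $c>0$. Then $E$ is nef, $\kappa(E)=0$, $K_S\cdot E=0$, and $E\cdot C=0$ for every component $C$ of $E$. The divisor $E$ is connected, because two of its connected components would be proportional by the Hodge index theorem, against $\kappa(E)=0$.

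Let $C$ be a component of $E$. If $C^2<0$, then $K_S\cdot C\geq0$, as $C$ is not a $(-1)$-curve. Otherwise $C$ is proportional to $E$ and $K_S\cdot C=0$. From $K_S\cdot E=0$ we deduce that $K_S\cdot C=0$ for all components $C$.

We have $\chi(\cO_E)=0$, so $\rH^1(E,\cO_E)\neq0$. Since $S$ is rational, this space is isomorphic to $\rH^2(S,\cO(-E))$. By Serre duality there is an effective divisor $G\sim K_S+E$. The surface $S$ is a splinter by Lemma~\ref{lemma:birational}, so it has a Frobenius splitting. This is given by a section of $\cO((1-p)K_S)$, whose divisor we write as $(p-1)\Gamma$. Then $G+\Gamma\sim_\QQ E$, and $\kappa(E)=0$ forces
\[
G+\Gamma=E.
\]
So $\Gamma$ is non-zero, is supported on $E$, and has degree zero on each component of $E$. By Zariski's lemma $\Gamma=aE$ with $0<a\leq1$. Since $G=(1-a)E$ is integral and the coefficients of $E$ are coprime, $a=1$.

Therefore $E\in\vert-K_S\vert$ and the splitting vanishes along $(p-1)E$. This implies that $E$ is reduced and compatibly split \cite[Theorem~1.4.10]{BK}. A Frobenius split curve is weakly normal \cite[Proposition~1.2.5]{BK}, so $E$, which lies on a smooth surface, is nodal. Being connected with trivial dualising sheaf, it is an elliptic curve or a cycle of rational curves; in the former case it is ordinary because it is Frobenius split.

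Suppose that $\cO_E(E)$ has finite order $m$. For $0<j<m$ the line bundle $\cO_E(jE)$ has no cohomology, so $\rH^1(S,\cO((m-1)E))=0$ by induction. Then $h^0(S,\cO(mE))=2$, against $\kappa(E)=0$. So $(S,E)$ is a Sakai pair. It is admissible by Theorem~\ref{thm:sakai}(A).

\medskip

Finally, define $B$ by $K_Y+B=\rho^*(K_S+E)$. The divisors $B$ and $\Theta+c\rho^*E$ are both $\QQ$-linearly equivalent to $-K_Y$. They have the same push-forward to $S$, because $\kappa(E)=0$. So their difference is exceptional and numerically trivial, and we get
\begin{equation}\label{eq:B}
B=\Theta+c\rho^*E.
\end{equation}
Thus $B$ is effective and contains every component of $\rho^{-1}(E)$. Factor $\rho$ into blow-ups of points. If the centre of a blow-up has multiplicity $\nu$ on the current anticanonical curve, then the exceptional curve has coefficient $\nu-1$ in $B$. So $\nu=0$ and $\nu=1$ are both impossible, and by induction each centre is a node. Hence $(Y,B)$ is a corner blow-up of $(S,E)$. The assertion on $\Theta$ follows from \eqref{eq:B}.
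\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (a) the pair is globally $+$-regular by Theorem~\ref{thm:known}(v). In case (b) it is so by Theorem~\ref{thm:sakai}(B) and Lemma~\ref{lemma:birational}. Moreover, in case (b) the pull-back of $-(K_X+\Delta)$ is $\QQ$-linearly equivalent to $B-\Delta_Y$, which has Iitaka dimension zero. So (a) and (b) exclude each other by Theorem~\ref{thm:known}(v).

Conversely, let $(X,\Delta)$ be globally $+$-regular. By Theorem~\ref{thm:known}(iii), $X$ is $\QQ$-factorial. Let $\mu\colon Y\to X$ be the minimal resolution. The divisor $\Delta_Y$ is effective, and $(Y,\Delta_Y)$ is globally $+$-regular by Lemma~\ref{lemma:birational}. Set $L=-(K_Y+\Delta_Y)$.

We show that $L$ is pseudo-effective. Let $f\colon Z\to Y$ be an adapted cover. Lemma~\ref{lemma:criterion} applied to $f\circ F^e$ gives $\rH^2(Z,\cO(-qf^*L))\neq0$. So $K_Z+qf^*L$ is linearly equivalent to an effective divisor for every $q$. Intersecting with the pull-back of a nef divisor $H$ on $Y$ and letting $q$ grow, we get $L\cdot H\geq0$.

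Let $L=P+N$ be the Zariski decomposition and set $\Theta=\Delta_Y+N$, so that $P=-(K_Y+\Theta)$. If $P$ is big, let $C$ be the union of all the curves on which $P$ has degree zero. Otherwise let $C$ be the support of $N$. In both cases $C$ is negative definite and contains the support of $N$. Let $c\colon Y\to X'$ be the contraction of $C$ given by Lemma~\ref{lemma:contraction}, and set $\Delta'=c_*\Delta_Y=c_*\Theta$. Since $P$ has degree zero on the contracted curves,
\[
K_Y+\Theta=c^*(K_{X'}+\Delta').
\]
By Lemma~\ref{lemma:birational} the pair $(X',\Delta')$ is globally $+$-regular, and hence so is $(Y,\Theta)$.

If $P$ is big, then $-(K_{X'}+\Delta')$ is ample by the Nakai--Moishezon criterion. By Lemma~\ref{lemma:ample}, $(X',\Delta')$ is globally $F$-regular. By Lemma~\ref{lemma:birational} so are $(Y,\Theta)$, $(Y,\Delta_Y)$ and $(X,\Delta)$. This is case (a). If $P$ is not big, then Lemma~\ref{lemma:not_semiample} and the inequality $\Delta_Y\leq\Theta$ give case (b).
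\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:points}]
Let $S_r$ be the blow-up at $r$ very general points. Nine very general points lie on a smooth ordinary cubic; let $E\subset S_9$ be its strict transform. For each non-zero class in $K_{S_9}^\perp\subset\Pic(S_9)$, the triviality of its restriction to $E$ is a proper closed condition on the points. So $K_{S_9}^\perp\to\Pic^0(E)$ is injective. Hence $(S_9,E)$ is a Sakai pair with no curves disjoint from $E$. By Theorem~\ref{thm:sakai} and Lemma~\ref{lemma:birational}, $S_r$ is a splinter for $r\leq9$.

Since $-K_{S_9}$ is not big, $S_r$ is neither globally $F$-regular nor of Fano type for $r\geq9$. For $r\geq10$ no cubic passes through the points, so $\vert-K_{S_r}\vert$ is empty and case (b) of Theorem~\ref{thm:main} does not occur either.
\end{proof}

\section{Graded splinters}\label{sec:graded}

Let $R$ be a normal graded domain of dimension $d+1\geq2$, with irrelevant ideal $\frakm$. After rescaling the grading, by \cite{Dem} we may write
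\[
R=\bigoplus_{n\geq0}\rH^0(X,\cO_X(\lfloor nD\rfloor)),\qquad D=\sum_i\frac{a_i}{b_i}D_i,
\]
where $X=\Proj R$, the $\QQ$-divisor $D$ is $\QQ$-Cartier and ample, the $D_i$ are distinct prime divisors, $b_i>0$ and $\gcd(a_i,b_i)=1$. Set
\[
\Delta=\sum_i\Bigl(1-\frac1{b_i}\Bigr)D_i.
\]
We use two results of Watanabe. The canonical module of $R$ is
\begin{equation}\label{eq:canonical}
\omega_R=\bigoplus_{n\in\ZZ}\rH^0(X,\cO_X(\lfloor K_X+\Delta+nD\rfloor))
\end{equation}
by \cite[Theorem~2.8]{Wat81}. The ring $R$ is strongly $F$-regular if and only if $(X,\Delta)$ is globally $F$-regular (\cite[Theorem~3.3]{Wat91}; see also \cite[\S5]{SS}).

\begin{theorem}\label{thm:graded}
The ring $R$ is a splinter if and only if $(X,\Delta)$ is globally $+$-regular. In particular, if $\dim R=3$, then $R$ is a splinter which is not strongly $F$-regular if and only if $(X,\Delta)$ is as in Theorem~\ref{thm:main}{\rm(b)}.
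\end{theorem}

\begin{proof}
The second assertion follows from the first and from Theorem~\ref{thm:main}.

Let $A$ be a module-finite extension domain of $R$. The module $\rH^{d+1}_\frakm(\omega_R)$ is the injective hull of $R/\frakm$, and its socle is its degree zero part $\rH^d(X,\cO_X(K_X))$. Therefore $R_\frakm\to A_\frakm$ splits if and only if a generator $\eta$ of the socle has non-zero image in
\[
\rH^{d+1}_\frakm(\omega_R)\otimes_RA=\rH^{d+1}_\frakm(\omega_R\otimes_RA).
\]
Moreover, $R$ is a splinter if and only if $R_\frakm$ is a splinter \cite{DT}.

Let $f\colon Z\to X$ be a finite cover such that $f^*D$ is Cartier. Such covers are adapted, and every finite cover is dominated by one of them. Set $M=f^*(K_X+\Delta)$ and
\[
R_f=\bigoplus_{n\geq0}\rH^0(Z,\cO_Z(nf^*D)),\qquad N_f=\bigoplus_{n\in\ZZ}\rH^0(Z,\cO_Z(M+nf^*D)).
\]
The ring $R_f$ is finite over $R$. By \eqref{eq:canonical} there is a natural graded map $\omega_R\otimes_RR_f\to N_f$, which sends the image of $\eta$ to $\eta_f\in\rH^d(Z,\cO_Z(M))=\rH^{d+1}_\frakm(N_f)_0$.

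For each prime divisor of $X$ there is an $n$ such that its coefficient in $K_X+\Delta+nD$ is an integer, and then a local generator of $\cO_X(\lfloor K_X+\Delta+nD\rfloor)$ pulls back to a local generator of $\cO_Z(M+nf^*D)$. Hence $\omega_R\otimes_RR_f\to N_f$ is an isomorphism in codimension $1$, and so it induces an isomorphism on $\rH^{d+1}_\frakm$. If $R$ is a splinter, we deduce that $\eta_f\neq0$ for all $f$. So $(X,\Delta)$ is globally $+$-regular by Lemma~\ref{lemma:criterion}.

Conversely, assume that $\eta$ dies in $\rH^{d+1}_\frakm(\omega_R\otimes_RA)$ for some $A$. We may assume that $A$ is normal and contains $R_f$ for some $f$ as above. Let $W$ be the complement of the zero locus of $\frakm$ in $\Spec A$. It is a finite cover of the punctured spectrum of $R_f$, which is a $\GG_m$-torsor over $Z$. Let $h\colon W\to Z$ be the projection. Then $\eta_f$ dies in
\[
\rH^{d+1}_\frakm(N_f\otimes_{R_f}A)=\rH^d(W,h^*\cO_Z(M)).
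\]
By Lemma~\ref{lemma:torsor} it dies on a finite cover of $Z$. So $(X,\Delta)$ is not globally $+$-regular.
\end{proof}

\section{Splinters over finite fields}\label{sec:finite}

In this section $k=\Fbar$. Choose $8$ points in general position on the smooth locus of a nodal plane cubic; this amounts to avoiding finitely many relations in $k^\times$. Their blow-up is a del Pezzo surface $S_8$ of degree $1$ with a nodal anticanonical curve $C$. Let $\nu\colon\PP^1\to C$ be the normalisation.

\begin{theorem}\label{thm:finite}
Let $k=\Fbar$.

\smallskip

{\rm (A)} Every globally $+$-regular pair of dimension $2$ over $k$ is globally $F$-regular. Every graded domain of dimension $3$ over $k$ which is a splinter is strongly $F$-regular.

\smallskip

{\rm (B)} Let $X$ be the blow-up of $S_8\times\PP^1$ along the graph of $\nu$. The smooth projective threefold $X$ is a splinter and $-K_X$ is not big. The section ring of any ample line bundle on $X$ is a graded splinter of dimension $4$ which is not strongly $F$-regular.
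\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(A)]
The group $\Pic^0(E)$ of a curve $E$ over $\Fbar$ is a torsion group, so there are no Sakai pairs over $k$. Splinters are normal, so we may apply Theorem~\ref{thm:main} and Theorem~\ref{thm:graded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(B)]
Let $\pi\colon X\to\PP^1$ be the projection and let $B$ be the strict transform of $C\times\PP^1$. This surface has multiplicity $1$ at the generic point of the graph, so $\cO_X(-B)\simeq\omega_{X/\PP^1}$.

The geometric generic fibre $(S,E)$ of $(X,B)$ is the blow-up of $S_8$ at a smooth point $x$ of $C$ which is not defined over $k$. Let $G$ be the exceptional curve. If $D$ is a class pulled back from $S_8$ and $a\neq0$, then the restriction $\cO_C(D)(-ax)$ of $D-aG$ to $E$ is non-trivial, since $x$ is transcendental over $k$. Applying this to the multiples of $E$ we see that $(S,E)$ is a Sakai pair. A curve disjoint from $E$ would have $a=0$, so it would come from a curve on $S_8$ of anticanonical degree zero; there is no such curve. Hence $(S,E)$ is admissible. Moreover $-K_X$ is not big, because $-K_S$ is not big.

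The fibres of $\pi$ are smooth rational surfaces, so $\rR^2\pi_*\cO_X(-B)\simeq\cO_{\PP^1}$ by duality. The $p$th power map of the ideal $\cO_X(-B)$ acts on this sheaf, and the action is non-zero at the generic point because $E$ is a cycle. So there is a global generator $u_0$ fixed by Frobenius.

Let $f\colon Z\to X$ be a finite cover. The coherent sheaf $\cG=\rR^2(\pi f)_*\cI_{B_Z}$ carries a Frobenius action, which fixes the image $u$ of $u_0$. The normalisation of an irreducible component of the reduced geometric generic fibre of $\pi f$ is a finite cover of $S$. Applying Lemma~\ref{lemma:survives} to it, we see that $u$ is non-zero at the generic point. By Lemma~\ref{lemma:frobenius_module}, and since $\PP^1$ is a splinter, the map $u\colon\cO_{\PP^1}\to\cG$ splits. So
\[
\rH^1(\PP^1,\omega_{\PP^1})\to\rH^1(\PP^1,\cG\otimes\omega_{\PP^1})
\]
is injective. By the Leray spectral sequence this map is the composite
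\[
\rH^3(X,\omega_X)\to\rH^3(Z,f^*\omega_X)\to\rH^3(Z,\cI_{B_Z}\otimes f^*\pi^*\omega_{\PP^1}).
\]
By Lemma~\ref{lemma:criterion}, $X$ is a splinter. It is not globally $F$-regular by Theorem~\ref{thm:known}(v). The last assertion follows from Theorem~\ref{thm:graded} and Watanabe's criterion.
\end{proof}

\begin{thebibliography}{CEMS18}

\bibitem[Art62]{Art62} M.~Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. \textbf{84} (1962).

\bibitem[Art70]{Art70} M.~Artin, \emph{Algebraization of formal moduli. II. Existence of modifications}, Ann. of Math. \textbf{91} (1970).

\bibitem[Bha12]{Bha} B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012).

\bibitem[BMP+23]{BMP} B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES \textbf{138} (2023).

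\bibitem[BPS16]{BPS} F.~Bogomolov, A.~Pirutka, and A.~Silberstein, \emph{Families of disjoint divisors on varieties}, Eur. J. Math. \textbf{2} (2016).

\bibitem[Bre06]{Bre} H.~Brenner, \emph{Tight closure and plus closure in dimension two}, Amer. J. Math. \textbf{128} (2006).

\bibitem[BM10]{BM} H.~Brenner and P.~Monsky, \emph{Tight closure does not commute with localization}, Ann. of Math. \textbf{171} (2010).

\bibitem[BK05]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[CTW16]{CTW} P.~Cascini, H.~Tanaka, and J.~Witaszek, \emph{Klt del Pezzo surfaces which are not globally $F$-split}, arXiv:1601.03578.

\bibitem[CEMS18]{CEMS} A.~Chiecchio, F.~Enescu, L.~E.~Miller, and K.~Schwede, \emph{Test ideals in rings with finitely generated anti-canonical algebras}, J. Inst. Math. Jussieu \textbf{17} (2018).

\bibitem[DT21]{DT} R.~Datta and K.~Tucker, \emph{Openness of splinter loci in prime characteristic}, arXiv:2103.10525.

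\bibitem[Dem88]{Dem} M.~Demazure, \emph{Anneaux gradu\'es normaux}, in Introduction \`a la th\'eorie des singularit\'es II, Hermann, 1988.

\bibitem[GT16]{GT} Y.~Gongyo and S.~Takagi, \emph{Surfaces of globally $F$-regular and $F$-split type}, Math. Ann. \textbf{364} (2016).

\bibitem[Har98]{Har} N.~Hara, \emph{Classification of two-dimensional $F$-regular and $F$-pure singularities}, Adv. Math. \textbf{133} (1998).

\bibitem[HH94]{HH} M.~Hochster and C.~Huneke, \emph{Tight closure of parameter ideals and splitting in module-finite extensions}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem[KV23]{KV} J.~Krah and C.~Vial, \emph{On proper splinters in positive characteristic}, arXiv:2309.02511.

\bibitem[Lip69]{Lip} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[Loc26]{LFG} \emph{Local fundamental group schemes of Frobenius-split varieties}, arXiv:2612.16072.

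\bibitem[Mum70]{Mum} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[Per06]{Per} J.~V.~Pereira, \emph{Fibrations, divisors and transcendental leaves}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[Sak01]{Sak} H.~Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. \textbf{220} (2001).

\bibitem[SS10]{SS} K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010).

\bibitem[Sin99]{Sin} A.~K.~Singh, \emph{$\QQ$-Gorenstein splinter rings of characteristic $p$ are $F$-regular}, Math. Proc. Cambridge Philos. Soc. \textbf{127} (1999).

\bibitem[Smi94]{Smi94} K.~E.~Smith, \emph{Tight closure of parameter ideals}, Invent. Math. \textbf{115} (1994).

\bibitem[Smi97]{Smi97} K.~E.~Smith, \emph{$F$-rational rings have rational singularities}, Amer. J. Math. \textbf{119} (1997).

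\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Tot00]{Tot} B.~Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. \textbf{48} (2000).

\bibitem[Wat81]{Wat81} K.-i.~Watanabe, \emph{Some remarks concerning Demazure's construction of normal graded rings}, Nagoya Math. J. \textbf{83} (1981).

\bibitem[Wat91]{Wat91} K.-i.~Watanabe, \emph{$F$-regular and $F$-pure normal graded rings}, J. Pure Appl. Algebra \textbf{71} (1991).

\end{thebibliography}

\end{document}
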